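\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\K}{\mathsf K}
\newcommand{\Hh}{\mathcal H}
\newcommand{\C}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\title{Large deviations for the linking number of closed random trajectories in $\Z^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the probability that two closed random walks of $n$ steps, started at neighbouring points, have linking number at least $k$. Minus its logarithm is of order $\min\{(k/n^{1/4})^{4/5},k^{1/2}\}$, and we identify the constants on both sides of the transition at $k=n^{2/3}$. This determines the free energy of catenation of ideal lattice rings, for which the exponent $4/3$ had been predicted.
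\end{abstract}

\section{Introduction}

The linking number of two disjoint closed trajectories in space counts, with signs, the passages of one over the other in a generic projection. Since Edwards \cite{Edwards}, it has been the basic measure of entanglement for ring polymers. Minus the logarithm of the probability of a large linking number is called the free energy of catenation.

We consider ideal rings on the lattice. Let $S$ be a simple random walk on $\Z^3$ started at $0$. Let $S'$ be an independent simple random walk on the dual lattice $o+\Z^3$, started at $o=(\frac12,\frac12,\frac12)$. For even $n$, let $\Pp_n$ be their law given $S_n=0$ and $S'_n=o$. The two lattices are disjoint as graphs in $\R^3$, so the two closed trajectories have a linking number $L_n$. Its law is symmetric.

In the physics literature, Brereton and Shah \cite{BS} related the linking constraint to a contact interaction, and Ferrari, Kleinert and Lazzizzera \cite{FKL} computed the second moment by field theory. Marko \cite{Marko} found that the typical linking number of two tethered ideal rings is of order $n^{1/4}$. From scaling arguments and simulations, he predicted that beyond this scale the free energy grows like $(k/n^{1/4})^{4/3}$. The rigorous results closest to ours concern other models: second moments for polygons with independent vertices in a box \cite{ABDKS,PML}, and a limit law for petal diagrams \cite{EHLN}. We know of no rigorous determination of the free energy for random walks. Our first result gives its order.

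\begin{thm}\label{thmorder}
There are $c,C>0$ such that, for every large even $n$ and every $k$ with $n^{1/4}(\log n)^2\le k\le n^2/20$,
$$
c\le\frac{-\log\Pp_n(L_n\ge k)}{\min\{(k/n^{1/4})^{4/5},\,k^{1/2}\}}\le C .
$$
\end{thm}

So, for lattice rings, large linking numbers are much more likely than the $4/3$ law predicts, and there is a transition at $k=n^{2/3}$. On each side of it we obtain an equivalent. We write $a\ll b$ when $a/b\to0$. Let $G_0=1.516\ldots$ be the expected number of visits of $S$ to $0$. Let $\kappa$ be the best constant in the Gagliardo--Nirenberg inequality $\|\varphi\|_4\le\kappa\|\nabla\varphi\|_2^{3/4}\|\varphi\|_2^{1/4}$ on $\R^3$.

\begin{thm}\label{thmdilute}
If $n^{1/4}(\log n)^{5/4}\ll k\ll n^{2/3}$, then
$$
-\log\Pp_n(L_n\ge k)\sim c_1\Big(\frac k{n^{1/4}}\Big)^{4/5},
\qquad c_1:=\frac59\Big(\frac{243}{4\kappa^4G_0}\Big)^{2/5}.
$$
\end{thm}

\begin{thm}\label{thmdense}
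If $n^{2/3}\ll k\ll n^2$, then $-\log\Pp_n(L_n\ge k)\sim c_2\sqrt k$, where $c_2\in(0,8\log6]$ is given by the variational formula \eqref{c2}.
\end{thm}

The two regimes come from different strategies. In the first, both walks stay in a common ball, so that they meet unusually often, and the signs of the meetings are slightly biased. In the second, each walk spends of the order of $\sqrt k$ steps circulating in a finite network, and $L_n$ is a product of two fluxes. We do not identify the constants when $k$ is comparable to $n^{2/3}$ or to $n^2$, and we do not solve \eqref{c2} in closed form.

Our starting point is the treatment by Phalempin \cite{Phalempin}, following P\`ene \cite{Pene}, of self-intersections in $\Z$-extensions. There, the number of crossings is a double sum of a local kernel along the trajectory. The kernel is frozen on a fine partition and replaced by its mean, which leaves a constant times an intersection local time. We follow this scheme, but three difficulties appear. The linking kernel has mean zero and is not summable, so the averaging must be applied to its square. The errors must be controlled with exponentially small probability, so martingale inequalities take the place of the mixing local limit theorem. Finally, we must show that the cost of meeting often and the cost of biasing the signs add up. For this we condition on the positions at the multiples of a fixed large time.

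We use Chen's moderate deviations for intersection local times \cite{Chen}, an inequality of Delyon \cite{Delyon}, and the method of mixtures \cite{PKL,APS}. A similar competition between confinement and bias is known for random walks in random scenery \cite{AC,GKS}. The proof of Theorem \ref{thmdense} ends with a covering argument in the spirit of \cite{CD} and an entropy bound as in \cite{Csiszar}.

Section \ref{model} describes the model. Section \ref{general} gives an inequality for double martingales under abstract hypotheses, which Section \ref{appli} applies to the two walks. Section \ref{proofdilute} proves Theorem \ref{thmdilute}, and Section \ref{proofdense} proves Theorems \ref{thmdense} and \ref{thmorder}. A technical lemma is left to the appendix.

\section{The model}\label{model}

We write $\Pp$ for the law of the unconditioned walks and $\rho(x):=1+|x|$. The notation $a\lesssim b$ means $a\le Cb$. Edges are oriented, and $e_i=(S_i,S_{i+1})$, $f_l=(S'_l,S'_{l+1})$.

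\subsection{Simple random walk}
Let $p_t(x):=\Pp(S_t=x)$ and $G:=\sum_{t\ge0}p_t$. We use the following facts from \cite[Chapter 1]{Lawler}. First, $p_t\lesssim t^{-3/2}$, and $p_t(x)\ge c_At^{-3/2}$ for large $t$ when $|x|\le A\sqrt t$ and $x$ has the parity of $t$. In particular
\begin{equation}\label{bridge}
\Pp_n\le Cn^3\,\Pp .
\end{equation}
Second, $G$ and its first and second differences are $O(\rho^{-1})$, $O(\rho^{-2})$ and $O(\rho^{-3})$ respectively.

For $\phi\ge0$, the Markov property gives $\E(\sum_i\phi(S_i))^p\le p!\,\|G*\phi\|_\infty^p$. This yields Khas'minskii's inequality, valid for any starting point:
\begin{equation}\label{khas}
\Pp\Big(\sum_i\phi(S_i)>2s\|G*\phi\|_\infty\Big)\le2e^{-s}.
\end{equation}

\subsection{The linking kernel}
Let $u_1,u_2,u_3$ be the canonical basis. Take an edge $e$ of $\Z^3$ with direction $u_a$ and midpoint $x$, and a dual edge $f$ with direction $u_b$ and midpoint $y$. Set $K(e,f):=0$ if $a=b$. Otherwise let $c$ be the third index, let $\epsilon_{abc}$ be the sign of the permutation, and set
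$$
K(e,f):=\tfrac16\,\epsilon_{abc}\big(G(x-y-\tfrac12u_c)-G(x-y+\tfrac12u_c)\big).
$$
Reversing an edge changes the sign of $K$. This is the lattice form of the Gauss kernel, and it has the following properties.
\begin{itemize}
\item[(K1)] The sum of $K(e,f)$ over the six edges $e$ leaving a vertex is zero. The same holds in the variable $f$.
\item[(K2)] If $e$ leaves $x$ and $f$ leaves $y$, then $|K(e,f)|\lesssim\rho(x-y)^{-2}$. Translating one edge by a unit vector changes $K$ by $O(\rho(x-y)^{-3})$.
\item[(K3)] For closed trajectories, $L_n=\sum_{i,l<n}K(e_i,f_l)$.
\item[(K4)] If $e^z$ is uniform among the edges leaving $z$, and $f$ is independent and uniform among those leaving $o$, then $\sum_z\E K(e^z,f)^2=\sigma^2:=G_0/27$.
\end{itemize}
To see this, identify dual edges with faces of $\Z^3$. The Laplacian $dd^*+d^*d$ on forms acts coordinatewise, with fundamental solution $G/6$. Up to the orientation convention, $K$ is the matrix of $d^*(dd^*+d^*d)^{-1}$. So (K1) follows from $d^*d^*=0$ and the symmetry between the two lattices.

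The current $j$ of a closed trajectory in $\Z^3$ equals $d^*\Sigma$ for a finite $2$-chain $\Sigma$. The current $j'$ of a closed dual trajectory satisfies $dj'=0$. Hence $\langle j,Kj'\rangle=\langle\Sigma,j'\rangle$, which is the linking number.

Finally, $\sum_x|\nabla G(x)/6|^2=G_0/6$. So, for fixed $f$, the sum of $K(e,f)^2$ over all oriented edges $e$ is $2\cdot\frac23\cdot\frac{G_0}6$, which gives (K4).

We use (K3) as the definition of $L_n$ for trajectories that are not closed.

\subsection{Circulations}
A circulation is a finitely supported function $Q\ge0$ on the oriented edges such that, at each vertex $x$, the incoming mass equals the outgoing mass $\mu_Q(x)$. Denote by $e^-$ the starting point of $e$, and set
$$
I(Q):=\sum_eQ(e)\log\frac{6Q(e)}{\mu_Q(e^-)},\qquad
\Lk(Q,Q'):=\sum_{e,f}Q(e)K(e,f)Q'(f),
$$
where $Q'$ is a circulation on the dual lattice. The function $I$ is the usual entropy of an empirical flow. It is nonnegative and homogeneous of degree one. We define
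\begin{equation}\label{c2}
c_2:=\inf\{I(Q)+I(Q'):\ \Lk(Q,Q')\ge1\}.
\end{equation}
By homogeneity,
\begin{equation}\label{homog}
I(Q)+I(Q')\ge c_2\sqrt{\Lk(Q,Q')}\qquad\text{whenever }\Lk(Q,Q')>0.
\end{equation}
There are two unit squares, through $0$ and through $o$, with linking number one. They give $c_2\le8\log6$.

\section{General results}\label{general}

In this section we make the following assumptions.
\begin{itemize}
\item[(a)] The variables $\omega_i,\omega'_l$, for $0\le i,l<N$, are independent and take finitely many values.
\item[(b)] $X_{il}$ is a real function of $\omega_0,\dots,\omega_i,\omega'_0,\dots,\omega'_l$.
\item[(c)] $\E_iX_{il}=\E'_lX_{il}=0$, where $\E_i$ integrates $\omega_i$ only and $\E'_l$ integrates $\omega'_l$ only.
\end{itemize}
Let $\bar X_{il}$ be the maximum of $|X_{il}|$ over the values of $\omega_i$ and $\omega'_l$. Set
$$
T:=\sum_{i,l}\E_i\E'_lX_{il}^2,\qquad\Theta:=\big\|(\bar X_{il})_{i,l}\big\|_{\ell^2\to\ell^2}.
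$$
Both quantities are random.

\begin{thm}\label{thmmart}
For every $\eps\in(0,1]$ there is $C_\eps$ such that, for all $x,s,T_0,\Theta_0>0$,
$$
\Pp\Big(\sum_{i,l}X_{il}\ge x,\ T\le T_0,\ \Theta\le\Theta_0\Big)
\le\exp\Big(-\frac{x^2}{2((1+\eps)T_0+C_\eps s\Theta_0^2)}\Big)+3e^{-s}.
$$
\end{thm}

The same bound holds for $-X$. We first recall an elementary estimate.

\begin{lem}\label{lempos}
Let $0\le\eta_i\le B_i$, where $\eta_i$ depends on $\omega_0,\dots,\omega_i$ and $B_i$ depends on $\omega_0,\dots,\omega_{i-1}$. For $\eps\in(0,1]$ and $s,B>0$,
$$
\Pp\Big(\sum_i\eta_i\ge(1+\eps)\sum_i\E_i\eta_i+\frac{sB}\eps,\ \max_iB_i\le B\Big)\le e^{-s}.
$$
\end{lem}

\begin{proof}
We have $e^y\le1+(1+\eps)y$ on $[0,\eps]$. So the exponential of $\frac\eps B\sum_i1_{B_i\le B}(\eta_i-(1+\eps)\E_i\eta_i)$ has mean at most one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmart}]
Let $w_i$ be the random probability measure $\frac13\delta_{\omega_i}+\frac23\mathrm{Law}(\omega_i)$, and define $w'_l$ likewise. The inequality $e^{y-y^2/6}\le1+y+y^2/3$, valid for all real $y$ \cite{Delyon}, shows that
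\begin{equation}\label{delyon}
\E_i\exp\big(u(\omega_i)-\tfrac12w_i(u^2)\big)\le1\qquad\text{whenever }\E_iu(\omega_i)=0 .
\end{equation}

\underline{Step 1.} Let $a_l(y)$ be the value of $\sum_iX_{il}$ when $\omega'_l$ is replaced by $y$, and let $\mathcal N:=\sum_lw'_l(a_l^2)$. Condition on $\omega$ and apply \eqref{delyon} successively to the $\omega'_l$. This gives $\E\exp(\theta\sum X_{il}-\theta^2\mathcal N/2)\le1$ for all $\theta$. Thus, for every $N_0>0$,
\begin{equation}\label{step1}
\Pp\Big(\sum X_{il}\ge x,\ \mathcal N\le N_0\Big)\le e^{-x^2/(2N_0)}.
\end{equation}

\underline{Step 2.} Now condition on $\omega'$, and work in the Euclidean space $\bigoplus_lL^2(w'_l)$. Let $m_i(u)$ be the vector whose $(l,y)$ coordinate is the value of $X_{il}$ at $\omega_i=u$, $\omega'_l=y$. Set
$$
M:=\sum_im_i(\omega_i),\qquad V:=\sum_i\int m_i(u)\otimes m_i(u)\,w_i(du).
$$
Then $\|M\|^2=\mathcal N$. Moreover $\langle\theta,V\theta\rangle\le\sum_i(\sum_l\bar X_{il}\|\theta_l\|)^2$, so $\|V\|\le\Theta^2$.

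By \eqref{delyon}, $\E\exp(\langle\theta,M\rangle-\frac12\langle\theta,V\theta\rangle)\le1$ for every vector $\theta$. Integrating in $\theta$ against the centered Gaussian law of covariance $\lambda^{-1}\mathrm{Id}$ gives
$$
\E\Big[\det(1+V/\lambda)^{-1/2}\exp\big(\tfrac12\langle M,(\lambda+V)^{-1}M\rangle\big)\Big]\le1 .
$$
Outside an event of probability $e^{-s}$, we thus have $\mathcal N\le(\lambda+\|V\|)(\tr V/\lambda+2s)$. With $\lambda=\Theta_0^2/\eps$, this gives
$$
\mathcal N\le(1+\eps)\tr V+2(1+\eps^{-1})s\Theta_0^2\qquad\text{when }\Theta\le\Theta_0 .
$$

\underline{Step 3.} We have $\tr V=\sum_{i,l}(w_i\otimes w'_l)(X_{il}^2)$. Every row and every column of $(\bar X_{il}^2)$ has sum at most $\Theta^2$. Apply Lemma \ref{lempos} with $B=\Theta_0^2$, first in $i$ given $\omega'$, then in $l$ given $\omega$. Outside an event of probability $2e^{-s}$, we get $\tr V\le(1+\eps)^2T+C_\eps s\Theta_0^2$ when $\Theta\le\Theta_0$. We conclude by \eqref{step1}, after renaming $\eps$.
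\end{proof}

\section{Application: two random walks}\label{appli}

By (K1), the array $X_{il}=K(e_i,f_l)$ satisfies (a)--(c) under $\Pp$, the variables $\omega_i,\omega'_l$ being the steps. To bound $T$ and $\Theta$, set
$$
H:=\sup_{x\in\R^3}\sum_{i<n}\rho(S_i-x)^{-2},\qquad Y:=\sum_{i,l<n}\rho(S_i-S'_l)^{-4},
$$
and define $H'$ in the same way from $S'$.

\begin{lem}\label{lemHY}
For $s\ge\log n$ and any starting points,
$$
\Pp(H>Cs)\le e^{-s},\qquad\Pp(Y>C\sqrt n\,s^{3/2})\le3e^{-s}.
$$
\end{lem}

\begin{proof}
The function $u(z)=(a+|z|^2)^{-1/4}$ satisfies $\Delta u\le-\frac14u/(a+|z|^2)$. Fix $a$ large. Taylor's formula then gives $p_1*u\le ue^{-c\rho^{-2}}$ for some $c>0$. So
$$
u(S_t-x)\exp\Big(c\sum_{i<t}\rho(S_i-x)^{-2}\Big)
$$
is a supermartingale, and $\E\exp(c\sum_{i<n}\rho(S_i-x)^{-2})\lesssim\sqrt n$ for $|x-S_0|\le2n$. Up to a constant, the supremum defining $H$ may be restricted to the lattice points of this ball. The first bound follows from a union bound.

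Given $S$, let $\phi(y):=\sum_{i<n}\rho(S_i-y)^{-4}$. Since $G*\rho^{-4}\lesssim\rho^{-1}$, the Cauchy--Schwarz inequality gives $\|G*\phi\|_\infty\lesssim\sqrt{nH}$. Now apply \eqref{khas} to $S'$.
\end{proof}

By (K2), $T\lesssim Y$. By the Schur test, $\Theta\lesssim\sqrt{HH'}$. Theorem \ref{thmmart} therefore gives
\begin{equation}\label{rough}
\Pp\big(|L_n|\ge C(n^{1/4}s^{5/4}+s^2)\big)\le Ce^{-s}\qquad(s\ge\log n).
\end{equation}
Together with \eqref{bridge}, this proves the left inequality of Theorem \ref{thmorder}. We next bound the probability from below.

\begin{prop}\label{propcirc}
If $1\ll k\ll n^2$, then $-\log\Pp_n(L_n\ge k)\le(c_2+o(1))\sqrt k$. Moreover $-\log\Pp_n(L_n\ge k)\lesssim\sqrt k$ for large $n$ and $1\le k\le n^2/20$.
\end{prop}

\begin{proof}
Take $Q,Q'$ with $\Lk(Q,Q')\ge1$. We may assume that their supports are connected and contain $0$ and $o$. Indeed, adding a small multiple of a path and of its reversal does not change $\Lk$, and changes $I$ arbitrarily little. Decomposing into cycles and rescaling slightly, we may also assume that their values are rational.

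Let $j=\sqrt k+O(1)$ be such that $j^2\ge k$ and $jQ,jQ'$ take integer values. By the BEST theorem \cite[Theorem 5.6.2]{Stanley}, the number of closed paths from $0$ that use each edge $e$ exactly $jQ(e)$ times is at least
$$
\prod_x(j\mu_Q(x)-1)!\Big/\prod_e(jQ(e))!,
$$
the products being over the support. By Stirling's formula, $S$ begins with such a path with probability at least $\exp(-jI(Q)-O(\log j))$. These paths have length $o(n)$, and $p_{2t}(0)$ decreases with $t$. So the same bound holds under $\Pp_n$, and likewise for $S'$.

The remaining parts of the two walks are independent closed walks. Reversing either of them preserves the law. By bilinearity, the average of $L_n$ over the four orientations is $j^2\Lk(Q,Q')\ge k$. So $L_n\ge k$ with conditional probability at least $1/4$. This proves the first claim. The second follows by taking two linked unit squares, since $4\lceil\sqrt k\,\rceil\le n$.
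\end{proof}

Comparing with \eqref{rough} at $k=n$ shows that $c_2>0$.

\section{Proof of Theorem \ref{thmdilute}}\label{proofdilute}

Set
$$
b:=(k/n^{1/4})^{4/5},\qquad v:=\sqrt n\,b^{3/2}.
$$
Then $k^2=vb$ and $\log n\ll b\ll n^{1/3}$, so that $b^3\ll v$. Fix a sequence $s$ with $b\ll s$ and $s^3\ll v$. An event is called \emph{negligible} if its probability is at most $e^{-Mb}$ for every fixed $M$ and all large $n$. By Lemma \ref{lemHY}, $H,H'\lesssim s$ outside a negligible event. Powers of $n$ are $e^{o(b)}$.

Let $\Lambda(\lambda):=\frac13\kappa^{-8/3}\lambda^{2/3}$. A direct computation gives
\begin{equation}\label{c1}
c_1=\inf_{\lambda>0}\Big(\frac1{2\lambda}+\Lambda\big(\lambda/\sigma^2\big)\Big)
=\inf_{\|\varphi\|_2=1}\Big(\frac1{2\sigma^2\|\varphi\|_4^4}+\frac13\|\nabla\varphi\|_2^2\Big).
\end{equation}
Here is a sketch of the argument. Given the positions at the multiples of a large time $t$, the variable $L_n$ has Gaussian tails, with a variance $Z$ which is a double sum of a nonnegative kernel. Replacing this kernel by its mean shows that $Z\ge\lambda v$ costs about $\Lambda(\lambda/\sigma^2)b$. Reaching the level $k$ then costs $k^2/(2\lambda v)=b/(2\lambda)$.

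Fix an odd integer $t$; the constants in this section may depend on it. Let $N:=\lfloor n/t\rfloor$. From now on $\omega_i$ is the $i$-th block of $t$ steps of $S$, and $\omega'_l$ is the $l$-th block of $S'$. We call $(S_{it})_{i\le N}$, together with the last $n-Nt$ steps, the \emph{skeleton} of $S$. For a function $\psi(z,\omega,\omega')$, write
$$
\Sigma(\psi):=\sum_{i,l<N}\psi(S_{it}-S'_{lt},\omega_i,\omega'_l),\qquad
\langle\psi\rangle:=t^{-2}\sum_z\E\,\psi(z,\omega_0,\omega'_0).
$$

\subsection{Replacing a kernel by its mean}
We use the following case of \cite[Theorem 2.2]{Chen}. Consider two independent copies of a symmetric walk started at $0$. Assume that its step has covariance $a\,\mathrm{Id}$, and a finite support which generates $\Z^3$. Let $J_N$ be the number of pairs of times up to $N$ at which the copies occupy the same site. If $1\ll b\ll N$, then for all $\lambda>0$,
\begin{equation}\label{chen}
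b^{-1}\log\Pp\big(J_N\ge\lambda\sqrt N\,b^{3/2}\big)\longrightarrow-a\kappa^{-8/3}\lambda^{2/3}.
\end{equation}

\begin{prop}\label{propmean}
Let $0\le\psi\lesssim\rho(z)^{-4}$, and let $m>0$ satisfy $m\ge\langle\psi\rangle$. For all $\lambda>0$,
$$
\limsup b^{-1}\log\Pp(\Sigma(\psi)\ge\lambda v)\le-\Lambda(\lambda/m).
$$
\end{prop}

\begin{proof}
Let $F(z):=\E\psi(z,\omega_0,\omega'_0)$. Apply Lemma \ref{lempos} in $i$ given $S'$, then in $l$ given $S$, with $B=Cs$. Outside a negligible event,
$$
\Sigma(\psi)\le(1+\eps)^2\Sigma(F)+O(s^2),
$$
and $s^2\ll v$. So it is enough to treat $\Sigma(F)$.

Let $\ell$ be the local time of $(S_{it})_{i<N}$, let $\tilde\ell$ be an independent copy, and let $J:=\sum_x\ell(x)\tilde\ell(x)$. For an integer $p$ and $z\in\Z^3$, the Cauchy--Schwarz inequality gives
$$
\E\Big(\sum_x\ell(x)\tilde\ell(x+z)\Big)^p
=\sum_{x_1,\dots,x_p}\E\prod_j\ell(x_j)\ \E\prod_j\ell(x_j+z)\le\E J^p .
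$$
By Minkowski's inequality, $\|\Sigma(F)\|_p\le mt^2\|J\|_p$.

Since $t$ is odd, \eqref{chen} applies to $(S_{it})_i$, with $a=t/3$. Including or not the two extreme times changes $J$ by $O(s)$ outside a negligible event. Hence $b^{-1}\log\Pp(t^2J\ge\lambda v)\to-\Lambda(\lambda)$. Lemma \ref{lemHY} also gives $\Pp(t^2J>Cy^{3/2}v)\le3e^{-yb}$ for all $y\ge1$. So, for $p=\lceil\beta b\rceil$,
$$
\limsup b^{-1}\log\E(t^2J/v)^p\le\sup_{y>0}\big(\beta\log y-\Lambda(y)\big).
$$
For $\beta=\frac23\Lambda(\lambda/m)$, the supremum is attained at $y=\lambda/m$. Markov's inequality gives the result.
\end{proof}

\subsection{Decomposition of the linking number}
Let $\K(z,\omega,\omega')$ be the sum of $K(e,f)$ over the edges of two blocks $\omega,\omega'$ whose starting points differ by $z$. Then
\begin{equation}\label{blocks}
L_n=\Sigma(\K)+O(H+H').
\end{equation}
By (K1), the terms of the sum defining $\K$ are orthogonal. So (K4) gives $\langle\K^2\rangle=\sigma^2$.

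Let $\Pi$ average the block $\omega$ given its total displacement, and let $\Pi'$ do the same for $\omega'$. Set
$$
\K^\circ:=(1-\Pi)(1-\Pi')\K,\qquad\K^*:=\K-\K^\circ,\qquad\Psi:=\Pi\Pi'\big[(\K^\circ)^2\big],
$$
$$
Z:=\Sigma(\Psi),\qquad\sigma_t^2:=\langle\Psi\rangle .
$$
The kernels $\K^\circ$ and $\K^*$ are $O(\rho(z)^{-2})$, are centered in each block, and are orthogonal. Hence $\langle(\K^*)^2\rangle=\sigma^2-\sigma_t^2$. The variable $Z$ depends only on the skeletons.

A block followed by the reversal of another block with the same displacement is a closed path. So $\K^\circ$ is an average of linking numbers of two closed paths of length $2t$. In particular $\K^\circ$ and $\Psi$ vanish when $|z|$ is large. The next lemma is proved in Appendix \ref{tech}.

\begin{lem}\label{lemsigma}
$\sigma_t\to\sigma$ as $t\to\infty$.
\end{lem}

\subsection{The upper bound}
Fix $\delta\in(0,1/4)$. For the arrays given by $\K^\circ$ and $\K^*$, the Schur test gives $\Theta\lesssim\sqrt{HH'}$. So we may take $\Theta_0=Cs$ in Theorem \ref{thmmart}, and then $s\Theta_0^2=o(v)$.

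\underline{Step 1: the remainder.} For $\K^*$, the quantity $T$ equals $\Sigma(F)$ for some $F(z)\lesssim\rho(z)^{-4}$ with $\langle F\rangle=\sigma^2-\sigma_t^2$. Choose $\lambda>0$ so small that $\delta^2/(5\lambda)>c_1$. By Proposition \ref{propmean} and Lemma \ref{lemsigma}, if $t$ is large then $\Pp(T\ge\lambda v)\le e^{-c_1b}$ for large $n$. Theorem \ref{thmmart} with $\eps=1$ and $T_0=\lambda v$ gives
$$
\Pp(\Sigma(\K^*)\ge\delta k)\le3e^{-c_1b}.
$$

\underline{Step 2: the main term.} Given the skeletons, the blocks are independent bridges. The array given by $\K^\circ$ satisfies (a)--(c) for this conditional law. Its quantities $T=Z$ and $\Theta$ are functions of the skeletons. Up to a negligible term, Theorem \ref{thmmart} gives
$$
\Pp\big(\Sigma(\K^\circ)\ge(1-2\delta)k\big)\le\E\exp\Big(-\frac{(1-2\delta)^2\,b}{2\big((1+\delta)Z/v+o(1)\big)}\Big),
$$
where $o(1)$ is deterministic. Split the range of $Z/v$ into finitely many short intervals and a half-line. Apply Proposition \ref{propmean} to $\Psi$, with $m=\sigma^2$. The right-hand side is then at most
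$$
\exp\Big(-b\,\inf_{\lambda>0}\Big(\frac{(1-2\delta)^2}{2(1+\delta)\lambda}+\Lambda(\lambda/\sigma^2)\Big)+o(b)\Big).
$$
Now use \eqref{blocks}, where $s\ll k$, and then \eqref{bridge} and \eqref{c1}. Letting $\delta\to0$, we obtain $\limsup b^{-1}\log\Pp_n(L_n\ge k)\le-c_1$.

\subsection{The lower bound}
Let $\varphi>0$ be smooth, with $\|\varphi\|_2=1$, and equal to a multiple of $e^{-|x|}$ outside a compact set. By density, the second infimum in \eqref{c1} may be restricted to such functions. Take $t$ so large that $\sigma_t>0$, and fix $\eps\in(0,1/2)$. Set
$$
R:=\sqrt{n/b},\qquad m:=t\lfloor(n-4R^2)/t\rfloor\sim n,\qquad\lambda:=\sigma_t^2\|\varphi\|_4^4 .
$$
Let $Z_m$ be the part of $Z$ coming from the first $m$ steps of both walks.

\underline{Step 1: a change of measure.} Let $h(x):=\varphi(x/R)$ and $U:=\log(h/(p_1*h))$. Taylor's formula gives, uniformly,
$$
U(x)=-R^{-2}\,\frac{\Delta\varphi}{6\varphi}(x/R)+O(R^{-3}).
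$$
Consider the chain which jumps from $x$ to a neighbour $y$ with probability $h(y)/(6\,p_1*h(x))$. It is reversible for the probability $\pi$ proportional to $h\cdot(p_1*h)$, and $\pi(x)\sim R^{-3}\varphi(x/R)^2$ uniformly. Given its starting point, its first $m$ steps have density
\begin{equation}\label{density}
\frac{h(S_m)}{h(S_0)}\exp\sum_{i<m}U(S_i)
\end{equation}
with respect to the simple random walk. Let $\nu$ be the law of two independent stationary copies of this chain, the second one translated by $o$.

Under $\nu$, the process $(S_{\lfloor R^2u\rfloor}/R)_{u\ge0}$ converges in law to the stationary diffusion with generator $\frac16\Delta+\frac13\nabla\log\varphi\cdot\nabla$. This diffusion is ergodic, with invariant density $\varphi^2$. Cut $[0,m)$ into intervals of length $\lfloor AR^2\rfloor$, use stationarity and the triangle inequality, and let $n\to\infty$ and then $A\to\infty$. This gives
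\begin{equation}\label{lln}
b^{-1}\sum_{i<m}U(S_i)\longrightarrow-\tfrac16\int\varphi\Delta\varphi=\tfrac16\|\nabla\varphi\|_2^2\qquad\text{in }L^1(\nu).
\end{equation}

Under $\nu$, a block has density $1+O(1/R)$ with respect to a block of the simple random walk. Since $\Psi$ has finite range,
$$
\E_\nu Z_m\sim m^2\sigma_t^2\sum_x\pi(x)^2\sim\lambda v .
$$
We have $\sum_x\pi(x)/h(x)\lesssim1$ and $U\lesssim R^{-2}$. So, by \eqref{density}, $\nu$ is bounded on the first $m$ steps by $e^{Cb}$ times a mixture of laws of pairs of simple random walks. As $Z_m\lesssim Y$, Lemma \ref{lemHY} gives a constant $C_1$ with $\nu(Z_m>C_1v)\le e^{-b}$. Also $Z_m\lesssim n^2$. It follows that $\nu(Z_m\ge(1-\eps)\lambda v)\ge c>0$ for large $n$.

Choose $A$ so that the four endpoints lie in the ball of radius $AR$ with $\nu$-probability at least $1-c/2$. By \eqref{lln} and \eqref{density}, there are starting points $x,x'$ in this ball from which two simple random walks satisfy
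$$
Z_m\ge(1-\eps)\lambda v,\qquad|S_m|\le AR,\qquad|S'_m|\le AR
$$
with probability at least $\exp(-(\frac13\|\nabla\varphi\|_2^2+\eps)b)$.

\underline{Step 2: closing the trajectories.} Since $t$ is odd, there is a multiple of $t$ in $[R^2,2R^2]$ with the parity of $x$. The walk $S$ is at $x$ at that time with probability at least $cR^{-3}$. After $m$ further steps, the remaining time is of order $R^2$. From any point of the ball that it may then occupy, the walk returns to $0$ at time $n$ with probability at least $cR^{-3}$. The same holds for $S'$. Since $\Psi\ge0$, we get
\begin{equation}\label{Zlow}
\Pp_n\big(Z\ge(1-\eps)\lambda v\big)\ge\exp\big(-(\tfrac13\|\nabla\varphi\|_2^2+\eps)b-O(\log n)\big).
\end{equation}

\underline{Step 3: from the variance to the linking number.} Let $\mathcal G$ be generated by $S$ and the skeleton of $S'$. Under $\Pp_n$, given $\mathcal G$, the variable $L_n$ is a constant plus a sum of independent variables, one for each block of $S'$. Each of them is $O(H)$. Let $W$ be the conditional variance of $L_n$.

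Given both skeletons, the terms of $\Sigma(\K^\circ)$ are orthogonal, and their sum is an orthogonal projection of $L_n-\E[L_n|\mathcal G]$. So the mean of $W$ given both skeletons is at least $Z$. Since $W\lesssim n^4$, on the event in \eqref{Zlow} we have $W\ge(1-2\eps)\lambda v$ with conditional probability at least $n^{-4}$ for large $n$.

Consider the event $\{W\ge(1-2\eps)\lambda v,\ H\le Cs\}$. It is invariant under the reversal of $S$, which preserves $\Pp_n$ and changes the sign of $\E[L_n|\mathcal G]$. Therefore
$$
\mathcal E:=\{W\ge(1-2\eps)\lambda v,\ H\le Cs,\ \E[L_n|\mathcal G]\ge0\}
$$
has probability at least $\exp(-(\frac13\|\nabla\varphi\|_2^2+\eps)b-o(b))$.

We now use Kolmogorov's exponential lower bound \cite[Theorem 5.2.2]{Stout}. It states that a sum of independent centered variables bounded by $B$, with variance $W$, exceeds $y$ with probability at least $\exp(-(1+\eps)y^2/(2W))$, provided that $y^2/W$ is large and $yB/W$ is small. On $\mathcal E$, take $y:=k\sqrt{W/((1-2\eps)\lambda v)}\ge k$. Then $y^2/W=b/((1-2\eps)\lambda)\to\infty$ and $yB/W\lesssim s\sqrt{b/v}\to0$. Hence
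$$
\liminf b^{-1}\log\Pp_n(L_n\ge k)\ge-\tfrac13\|\nabla\varphi\|_2^2-\eps-\frac{1+\eps}{2(1-2\eps)\sigma_t^2\|\varphi\|_4^4}.
$$
Let $\eps\to0$ and $t\to\infty$, and optimize in $\varphi$. By Lemma \ref{lemsigma} and \eqref{c1}, the right-hand side tends to $-c_1$. This proves Theorem \ref{thmdilute}.\qed

\section{Proof of Theorems \ref{thmdense} and \ref{thmorder}}\label{proofdense}

Assume that $n^{2/3}\ll k\ll n^2$. In this section $b:=\sqrt k$, so that $n^{1/3}\ll b\ll n$, and negligible events are defined with this $b$. Fix a sequence $s$ such that
$$
b\ll s\le b(\log n)^{1/10},\qquad\sqrt n\,s^{3/2}\ll b^3 .
$$
By Proposition \ref{propcirc}, it remains to bound the probability from above. We show that $L_n$ is determined, up to $o(k)$, by a small amount of information on each walk separately.

\subsection{Freezing the kernel}
Identify the dual lattice with $\Z^3$ by translation, and consider dyadic cubes of side $r$, with $1\le r\le4n$. Let $q:=\log n$ and $\tau:=b(\log n)^{-6}$. A cube $B$ of side $r$ is \emph{heavy} for $S$ if $S_i\in B$ for more than $\tau r^2$ times $i<n$. Let $\Hh$ be the set of heavy cubes for $S$, and let $\Hh'$ be that for $S'$.

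\begin{lem}\label{lemheavy}
Outside a negligible event, $|\Hh|,|\Hh'|\le(\log n)^{23}$.
\end{lem}

\begin{proof}
Let $D$ be a union of $j:=\lceil(\log n)^{21}\rceil$ distinct cubes of side $r$. Then $\|G*1_D\|_\infty\lesssim|D|^{2/3}=r^2j^{2/3}$. By \eqref{khas}, all these cubes are heavy with probability at most $2\exp(-c\tau j^{1/3})\le2\exp(-cb\log n)$. There are $O(\log n)$ values of $r$, and $\exp(O(j\log n))=e^{o(b)}$ choices of cubes within reach of the walk.
\end{proof}

The \emph{label} of $S$ consists of $\Hh$ and, for each $B\in\Hh$ and each of the six directions, the number of steps in that direction starting from $B$. Call it \emph{admissible} if $|\Hh|\le(\log n)^{23}$. There are $e^{o(b)}$ admissible labels. The same definitions apply to $S'$.

\begin{prop}\label{propfreeze}
There is a function $\widehat L$ of the two labels, with $|\widehat L|\lesssim n^2$, such that $\{|L_n-\widehat L|>\delta k\}$ is negligible under $\Pp$ for every $\delta>0$.
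\end{prop}

\begin{proof}
We partition the pairs of sites within reach of the walks into products $B\times B'$ of dyadic cubes with a common side $r$. Take the maximal products such that $\operatorname{dist}(B,B')\ge qr$, and then the remaining pairs of single sites. By maximality, $\operatorname{dist}(B,B')\lesssim qr$. So each cube is paired with $O(q^3)$ others.

Choose a site in each cube $B$. For an edge $e$ leaving a site of $B$, let $e_B$ be its translate leaving the chosen site. Fix two deterministic sets of cubes $\Hh,\Hh'$. If $e$ leaves $x$, $f$ leaves $y$, and $B\times B'$ is the product containing $(x,y)$, set
$$
\widehat K(e,f):=K(e_B,f_{B'})\,1_{B\in\Hh}\,1_{B'\in\Hh'} .
$$
Define $\widehat L:=\sum_{i,l<n}\widehat K(e_i,f_l)$, taking for $\Hh,\Hh'$ the actual sets of heavy cubes. This is a function of the labels.

For fixed $\Hh,\Hh'$, the kernel $K-\widehat K$ satisfies (K1). By (K2),
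$$
|K-\widehat K|(e,f)\lesssim\rho(x-y)^{-2}\big(q^{-1}+1_{B\notin\Hh}+1_{B'\notin\Hh'}\big).
$$
We apply Theorem \ref{thmmart} to this kernel, on the event where $\Hh,\Hh'$ are the sets of heavy cubes, $H,H'\lesssim s$ and $Y\lesssim\sqrt n\,s^{3/2}$. On this event $T\lesssim\sqrt n\,s^{3/2}=o(b^3)$.

To bound $\Theta$, use the Schur test for each of the three terms. The first contributes $O(s/q)$. The matrix given by the third has column sums $O(s)$. Its row sums are $O(q^3\tau\log n)$: at each of the $O(\log n)$ scales $r$, there are $O(q^3)$ cubes $B'$, each visited at most $\tau r^2$ times, and the entries are $O(r^{-2})$. The second term is symmetric to the third. Hence
$$
\Theta\lesssim s/q+(q^3\tau s\log n)^{1/2}\lesssim s/\log n,\qquad s\Theta^2=o(b^3).
$$
With $x=\delta b^2$, Theorem \ref{thmmart} gives a negligible bound, uniformly in $\Hh,\Hh'$. We conclude by Lemmas \ref{lemHY} and \ref{lemheavy}, and a union bound over the $e^{o(b)}$ choices of $\Hh,\Hh'$.
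\end{proof}

\subsection{The entropy of a label}

\begin{lem}\label{lementropy}
Let $\C$ be a nonempty set of closed paths of length $n$ from $0$. Let $Q_\C(e)$ be the mean number of traversals of $e$ under $\Pp(\cdot\,|\C)$. Then $Q_\C$ is a circulation, and $I(Q_\C)\le-\log\Pp(\C)$.
\end{lem}

\begin{proof}
An average of circulations is a circulation. The quantity $-\log\Pp(\C)$ is the relative entropy of $\Pp(\cdot\,|\C)$ with respect to $\Pp$. By the chain rule, it is the sum over $i<n$ of the mean relative entropy of the $i$-th step, given the past, with respect to the uniform law. Group the terms according to the value of $S_i$. By convexity of the relative entropy, the sum is at least $I(Q_\C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdense}]
Fix $\delta\in(0,1/3)$. Let $\C$ be the set of closed paths with a given admissible label, and let $\C'$ be such a set on the dual lattice. The function $\widehat L$ is constant on $\C\times\C'$. We claim that, for large $n$, if this constant is at least $(1-\delta)k$, then
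\begin{equation}\label{cell}
\Pp(\C\times\C')\le\exp\big(-c_2\sqrt{(1-3\delta)k}\big).
\end{equation}
We may assume that $\Pp(\C\times\C')\ge e^{-c_2b}$. By Proposition \ref{propfreeze}, the event $|L_n-\widehat L|>\delta k$ then has conditional probability at most $e^{-b}$ given $\C\times\C'$. Both variables are $O(n^2)$. So, by independence and bilinearity,
$$
\Lk(Q_\C,Q_{\C'})=\E[L_n\,|\,\C\times\C']\ge(1-3\delta)k .
$$
Now \eqref{cell} follows from Lemma \ref{lementropy} and \eqref{homog}.

Up to a negligible event, the pairs of closed paths with $L_n\ge k$ are covered by $e^{o(b)}$ such products. By \eqref{bridge},
$$
\Pp_n(L_n\ge k)\le\exp\big(-(c_2\sqrt{1-3\delta}-o(1))\,b\big).
$$
Letting $\delta\to0$ and using Proposition \ref{propcirc} ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmorder}]
The left inequality was obtained from \eqref{rough}. Suppose that the right one fails. Then the ratio tends to infinity along some sequence $(n,k)$ in the stated range. Passing to a subsequence, either $k/n^{2/3}\to0$, or $k/n^{2/3}$ is bounded from below. The first case contradicts Theorem \ref{thmdilute}. In the second case the denominator is of order $\sqrt k$, which contradicts Proposition \ref{propcirc}.
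\end{proof}

\appendix

\section{Technical lemma}\label{tech}

We prove Lemma \ref{lemsigma}. Here the constants do not depend on $t$.

Since $\Pi$ and $\Pi'$ are commuting orthogonal projections,
$$
0\le\sigma^2-\sigma_t^2\le\langle(\Pi\K)^2\rangle+\langle(\Pi'\K)^2\rangle .
$$
By symmetry we treat only the first term. Let $A(f):=\sum_{i<t}K(e_i,f)$, so that $\Pi A(f)=\E[A(f)|S_t]$. By (K1), the contributions to $\Pi\K$ of the $t$ steps of the second block are orthogonal. Summing over $z$ gives
$$
\langle(\Pi\K)^2\rangle=\frac1{6t}\sum_f\E\,(\Pi A(f))^2 .
$$
Fix $a\ge1$, and write $A=A_1+A_2$, where $A_1$ contains the terms with $|S_i-f^-|\le a$. For each $f$, the sum $A_2(f)$ is a martingale. So (K2) gives
$$
\sum_f\E(\Pi A_2(f))^2\le\sum_f\E A_2(f)^2\lesssim t/a .
$$
Let $\ell(x):=\#\{i<t:S_i=x\}$. Then $\sum_f(\Pi A_1(f))^2\lesssim a^6\sum_x(\Pi\ell(x))^2$. As $a$ is arbitrary, it remains to prove that
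\begin{equation}\label{last}
\E\sum_x(\Pi\ell(x))^2=o(t).
\end{equation}

Let $\mathcal A:=\{p_t(S_t)\ge t^{-7/4}\}$. We have
$$
\Pp(\mathcal A^c)\le\Pp(|S_t|>t^{5/9})+Ct^{5/3-7/4}\longrightarrow0 .
$$
Also $\|\sum_x\ell(x)^2\|_2\lesssim t$, because the total number of visits to a site has a geometric tail. By the Jensen and Cauchy--Schwarz inequalities, the contribution of $\mathcal A^c$ to \eqref{last} is $o(t)$.

On $\mathcal A$, use the formula $\Pp(S_i=x|S_t=y)=p_i(x)p_{t-i}(y-x)/p_t(y)$, and bound the factor with the longer time by $Ct^{-3/2}$. This gives
$$
\Pi\ell(x)\lesssim t^{1/4}\big(\rho(x)^{-1}+\rho(x-S_t)^{-1}\big).
$$
The contribution of $\mathcal A$ to \eqref{last} is therefore at most
$$
Ct^{1/4}\sum_{i<t}\E\big[\rho(S_i)^{-1}+\rho(S_i-S_t)^{-1}\big]\lesssim t^{3/4}.
$$
This proves \eqref{last}, and the lemma.\qed

\end{document}
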